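\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathcal M}
\newcommand{\n}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1:}}
\newcommand{\pfclaim}[1]{\smallskip\noindent\textbf{Proof of Claim #1:}}

\title{On the models of a complete theory of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

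\begin{document}

\begin{abstract}
We show that there is a single complete theory of II$_1$ factors whose separable models are as hard to classify up to isomorphism as arbitrary separable metric structures. The same holds with the theory replaced by any Borel invariant. The proof combines two back-and-forth constructions with Ehrenfeucht--Fra\"iss\'e games. We also show that ultrapowers do not determine property (T) factors: in an explicit family of such factors, almost all members are elementarily equivalent to one another and to all of their amplifications.
\end{abstract}
\maketitle

\section{Introduction}

The isomorphism problem for separable II$_1$ factors was at first a matter of finding examples. Murray and von Neumann found two, and McDuff \cite{MD} eventually found continuum many. Attention later turned to the difficulty of the problem itself. Sasyk and T\"ornquist \cite{ST} proved that isomorphism of II$_1$ factors is not Borel and cannot be classified by countable structures. T\"ornquist conjectured that it is universal among orbit equivalence relations of the unitary group; see \cite{TL}.

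Model theory supplies a much simpler invariant. The theory of a factor is determined by a sequence of real numbers, and two factors have the same theory exactly when they have isomorphic ultrapowers. This invariant has proved surprisingly fine. Boutonnet, Chifan, and Ioana \cite{BCI} showed that it separates McDuff's examples, and Goldbring and Hart \cite{GH} bounded the quantifier-depth needed to do so. More recently, Peterson \cite{Pe} used property (T) and deformation/rigidity to separate $L(\SL_3(\Z))$ from $L(\mathbb F_2)$ and to obtain continuum many theories of full factors. Ando and Goldbring \cite{AG} proved that the theory of a matrix ultraproduct distinguishes it from its nontrivial amplifications; see also \cite{AT}.

It is therefore natural to ask how much of the isomorphism problem is left once the theory is known. Farah, Hart, and Sherman \cite{FHS} showed that every complete theory of II$_1$ factors has continuum many separable models. Our main result says that the entire problem can be left. Call an equivalence relation \emph{complete} if it is Borel bireducible with the most complicated orbit equivalence relation of a Polish group. This is the complexity of isomorphism of all separable metric structures.

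\begin{thmA}
Let $F$ be a Borel equivalence relation on the space of separable II$_1$ factors such that isomorphic factors are $F$-equivalent. Then there is an $F$-class on which isomorphism is complete.

In particular, there is a complete theory of II$_1$ factors such that isomorphism of its separable models is complete. The theory can be chosen so that its models are full, and it can be chosen so that they are McDuff.
\end{thmA}

When $F$ has only one class, the theorem says that isomorphism of II$_1$ factors is complete, which contains T\"ornquist's conjecture. The point of Theorem A is the restriction to one class of an arbitrary $F$. For this we have to code metric spaces in factors in such a way that $F$ sees no trace of the space.

One might expect property (T) to close the gap between elementary equivalence and isomorphism. Our second result shows that it does not. For irrational $\theta$, let
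$$\m_\theta:=L^\infty(\R^3/\Z^3)\rtimes(\Z^3\rtimes \SL_3(\Z)),\qquad (m,g)\cdot z=gz+\theta m.$$

\begin{thmB}\
\begin{enumerate}
\item Each $\m_\theta$ is a II$_1$ factor with property (T), and it is stably isomorphic to $\m_{\theta'}$ for only countably many $\theta'$. Nevertheless, there is a conull set $\Theta\subseteq\R$ such that all the factors $\m_\theta^t$, for $\theta\in\Theta$ and $t>0$, are elementarily equivalent.
\item There are continuum many icc property (T) groups whose factors are elementarily equivalent and pairwise not stably isomorphic.
\end{enumerate}
\end{thmB}

Thus a property (T) factor can have all of $\R_+$ as its first-order fundamental group in the sense of \cite{GH}. Two classical consequences of property (T) therefore fail for ultrapowers: Connes' theorem \cite{Co} that the fundamental group is countable, and Popa's theorem \cite{PoICM} that $G\mapsto L(G)$ is countable-to-one.

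Section 2 collects what we need from logic and from rigidity theory. In Section 3 we prove Theorem A. We construct one sequence of operators in which every Polish metric space is coded by a \emph{subset of the index set}. We then record that subset using two linear orders that $F$ cannot tell apart, and pass to II$_1$ factors. The construction borrows Fra\"iss\'e limits, Elliott's approximate intertwining, and the gated amalgams and prisms of median geometry. Hiding information in a pair of back-and-forth equivalent structures is a technique of Ash and Knight \cite{AK}. Section 4 contains the proof of Theorem B, which is independent of Section 3, and a consequence of Theorem A for other classes of structures.

A few conventions are in force throughout. The amplification of $\m$ by $t$ is written $\m^t$, and $\mathcal R$ is the hyperfinite II$_1$ factor. Hilbert spaces in Sections 2 and 3 are real, and an isomorphism between them is called orthogonal. Weak closures of sets of operators refer to the weak operator topology.

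\section{Preliminaries}

\subsection{Logic}

We code a separable II$_1$ factor by the joint $*$-moments of a generating sequence of contractions. The codes form a standard Borel space. Suprema and infima over the unit ball can be computed over the rational $*$-polynomials in the generators that have norm at most $1$. By induction on formulae, the value of a sentence is thus a Borel function of the code. A theory is determined by countably many sentences, so elementary equivalence is a Borel equivalence relation.

Recall that $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $r$ with $xEy\Leftrightarrow r(x)E'r(y)$. For a metric $d$ on $\N$, let $X_d$ be the completion of $(\N,d)$.

\begin{fact}\label{complete}\
\begin{enumerate}
\item \cite{GK} The relation ``$X_d$ is isometric to $X_{d'}$'' is complete.
\item \cite{EF} Isomorphism of separable metric structures, in particular of II$_1$ factors, is Borel reducible to an orbit equivalence relation of a Polish group.
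\end{enumerate}
\end{fact}

Let $\LO$ be the space of linear orders on $\N$. For countable structures and $\gamma<\omega_1$, write $A\equiv_\gamma B$ if player II wins the Ehrenfeucht--Fra\"iss\'e game in which player I accompanies the moves by a decreasing sequence of ordinals below $\gamma$. Such structures satisfy the same $L_{\omega_1\omega}$-sentences of quantifier rank at most $\gamma$.

\begin{lemma}\label{hide}
Let $F$ be a Borel equivalence relation on $\LO^\N$ such that $\vec L\,F\,\vec L'$ whenever $L_i\cong L_i'$ for all $i$. Then there are nonisomorphic $L^0,L^1\in\LO$ such that $\{L^0,L^1\}^\N$ is contained in one $F$-class.
\end{lemma}

\begin{proof}
View a pair $(\vec L,\vec L')$ as a single countable structure: the disjoint union of all the orders, each named by its own unary predicate. The structures arising from pairs in $F$ form an isomorphism-invariant Borel class. By the L\'opez-Escobar theorem \cite[16.8]{Ke}, this class is defined by an $L_{\omega_1\omega}$-sentence, say of rank $\gamma$.

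The relation $\equiv_\gamma$ on $\LO$ is Borel and isomorphism is not \cite{FS}. So there are nonisomorphic $L^0\equiv_\gamma L^1$. If $\vec L,\vec L'\in\{L^0,L^1\}^\N$, then II wins the game between $(\vec L,\vec L')$ and $(\vec L,\vec L)$ by playing separately in each component. The second pair is in $F$, hence so is the first.
\end{proof}

\subsection{Gaussian actions and rigidity}

An orthogonal representation $\rho$ of a countable group on $H$ gives a probability measure preserving Gaussian action; see \cite{Fu}. It is free when $\rho$ is faithful. The real $L^2$-functions of mean zero form the space $\bigoplus_{n\geq1}H^{\odot n}$ of symmetric tensors. On this space $g$ acts by $\Exp(\rho(g))$, where
$$\Exp(w):=\bigoplus_{n\ge1}w^{\odot n}.$$
The map $\Exp$ is weakly continuous on contractions. The rotations and a reflection of $H\oplus H$ show that Gaussian actions are s-malleable in Popa's sense.

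\begin{fact}\label{rigid}\
\begin{enumerate}
\item \cite[Theorem 1.1]{PV} Let $G$ be a finite direct product of nonamenable, weakly amenable, bi-exact groups. For every free ergodic probability measure preserving action $G\curvearrowright\Omega$, the algebra $L^\infty(\Omega)$ is the only Cartan subalgebra of $L^\infty(\Omega)\rtimes G$ up to unitary conjugacy.
\item \cite[Theorem 0.3]{Po} Let $G$ have no nontrivial finite normal subgroup. Let $G\curvearrowright\Omega$ be free, s-malleable, and weakly mixing on an infinite normal subgroup with property (T). Suppose that its orbit relation is isomorphic to the $t$-amplification of that of a free ergodic action $G'\curvearrowright\Omega'$. Then $1/t$ is an integer, and some subgroup of $G'$ of index $1/t$ has an invariant set of measure $t$ on which its action is conjugate to $G\curvearrowright\Omega$, through an isomorphism of the groups.
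\end{enumerate}
\end{fact}

Fix a torsion-free cocompact lattice $\Gamma$ in $\mathrm{Sp}(2,1)$. It is hyperbolic and has property (T) and trivial center. Let $\Lambda$ be a free group of countably infinite rank. Given a faithful orthogonal representation $\pi$ of $\Lambda$, let $\m_\pi$ be the crossed product of the Gaussian action of $\Gamma\times\Lambda$ associated with $\lambda_\Gamma\otimes\pi$. Put $\kappa_\pi(g):=\Exp(1\otimes\pi(g))$ for $g\in\Lambda$.

\begin{lemma}\label{koopman}
$\m_\pi$ is a full II$_1$ factor. If $\m_\pi\cong\m_{\pi'}^t$, then there are $\delta\in\operatorname{Aut}(\Lambda)$ and an orthogonal operator $U$ with $U\kappa_\pi(g)U^*=\kappa_{\pi'}(\delta g)$ for all $g\in\Lambda$.
\end{lemma}

\begin{proof}
The action is free, and it is mixing on $\Gamma$. It is strongly ergodic by property (T), and $\Gamma\times\Lambda$ is not inner amenable. Hence $\m_\pi$ is full \cite{Ch}.

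Fact \ref{rigid}(1) turns an isomorphism $\m_\pi\cong\m_{\pi'}^t$ into an isomorphism of orbit relations as in Fact \ref{rigid}(2). Finite index subgroups of $\Gamma\times\Lambda$ act ergodically, so $t=1$ and the actions are conjugate through an automorphism $\delta$ of $\Gamma\times\Lambda$. Every homomorphism $\Gamma\to\Lambda$ is trivial, so $\delta(\Gamma)=\Gamma$. Therefore $\delta$ also preserves the centralizer of $\Gamma$, which is $\Lambda$.
\end{proof}

\section{The main result}

\subsection{From operators to factors}

For a sequence $S=(S_i)_{i\in\N}$ of contractions on $K=\ell^2$, set $[S]:=\{1\}\cup\{S_i,S_i^*:i\in\N\}$. Such sequences are coded by their matrix coefficients.

\begin{prop}\label{factor}
There is a Borel assignment $S\mapsto\m(S)$ of full II$_1$ factors with the following properties.
\begin{enumerate}
\item If $US_iU^*=S'_{\alpha(i)}$ for all $i$, where $U$ is orthogonal and $\alpha$ is a permutation of $\N$, then $\m(S)\cong\m(S')$.
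\item If $\m(S)$ and $\m(S')$ are stably isomorphic, then some orthogonal operator on $\ell^2\otimes K$ conjugates $1\otimes[S]$ onto $1\otimes[S']$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda$ have free basis $\{s_i,r_i:i\in\N\}$, and call these elements and their inverses \emph{letters}. Put
$$\Phi(s_i):=\tfrac1{10}(4+S_i),\qquad \Phi(r_i):=\tfrac12,\qquad \Phi(x^{-1}):=\Phi(x)^*,$$
and extend $\Phi$ multiplicatively along reduced words, with $\Phi(e)=1$. Then $\|\Phi(g)\|\le2^{-|g|}$, while $\|\Phi(x)\|\geq3/10$ for each letter $x$. So the letters are exactly the $g$ with $1/4<\|\Phi(g)\|<1$.

We dilate $\Phi$ as in \cite{Bo}. Take isometries $W_g$, $g\in\Lambda$, from $K$ into a larger space, with pairwise orthogonal ranges. Set $J_e:=W_e$. For a letter $x$ with $|gx|=|g|+1$, set
$$J_{gx}:=J_g\Phi(x)+W_{gx}\bigl(1-\Phi(x)^*\Phi(x)\bigr)^{1/2}.$$
Adding the vertices of the Cayley tree one leaf at a time shows that $J_h^*J_g=\Phi(h^{-1}g)$ for all $g,h$. Thus $\pi(h)J_g:=J_{hg}$ defines an orthogonal representation on the closed span of the spaces $J_gK$. It is faithful, since $\|J_e^*\pi(g)J_e\|\le1/2$ for $g\neq e$.

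Let $\m(S):=\m_\pi$. This factor is generated by the group unitaries and the exponentials of countably many Gaussian variables. Their joint moments are Borel functions of the coefficients of $\Phi$, so the assignment is Borel. Under the hypothesis of (1), $\pi$ and $\pi'$ are equivalent up to a permutation of the $s_i$. This proves (1).

\claim1 If $w$ lies in the weak closure of $\pi(\Lambda)$ but not in $\pi(\Lambda)$, then $\|w\|\le1/2$ and the range of $w$ is contained in some $J_hK$. Moreover, every $\frac12J_hJ_h^*$ lies in this weak closure.

\pfclaim1 Write $w=\lim\pi(g_n)$ with the $g_n$ distinct. If $|g_n|$ is unbounded, then $w=0$. Otherwise, after passing to a subsequence, $g_n=hx_ny_n$ in reduced form, where $h$ is fixed and the $x_n$ are distinct letters. Fix $a,b\in\Lambda$. For large $n$, neither $x_n$ nor its inverse occurs in $a$ or $b$, and so
$$J_a^*\pi(x_ny_n)J_b=\Phi(a^{-1})\Phi(x_n)\Phi(y_nb)=J_a^*\bigl(J_e\Phi(x_n)J_e^*\pi(y_n)\bigr)J_b.$$
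Hence $\pi(h)^{-1}w$ is a weak limit of operators of norm at most $1/2$ with range in $J_eK$. The same computation gives $\pi(r_n)\to\frac12J_eJ_e^*$, and conjugating by $\pi(h)$ finishes the proof.

\medskip
Regard $Z_h:=\ell^2(\Gamma)\otimes J_hK$ as a subspace of the first summand of the space on which $\kappa_\pi$ acts.

\claim2 The $Z_h$ are exactly the maximal subspaces among those of the form $\ker(z-\frac12)$, with $z$ in the weak closure of $\kappa_\pi(\Lambda)$.

\pfclaim2 By compactness, these $z$ are the operators $\Exp(1\otimes w)$ with $w$ in the weak closure of $\pi(\Lambda)$. If $w\in\pi(\Lambda)$, the kernel is zero. Otherwise, by Claim 1, $z$ has norm at most $1/4$ on tensors of degree at least two, and the kernel lies in some $Z_h$. The choice $w=\frac12J_hJ_h^*$ gives $Z_h$ itself. Finally, distinct $Z_h$ intersect trivially, since $\|J_h^*J_g\|\le1/2$ for $g\ne h$.

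\medskip
Now suppose that $\m(S)$ and $\m(S')$ are stably isomorphic, and take $U,\delta$ from Lemma \ref{koopman}. By Claim 2, $UZ_e=Z'_h$ for some $h$. After replacing $U$ by $\kappa_{\pi'}(h)^{-1}U$ and composing $\delta$ with an inner automorphism, we have $UZ_e=Z_e'$. Compressing to these subspaces gives
$$U(1\otimes\Phi(g))U^*=1\otimes\Phi'(\delta g)\qquad(g\in\Lambda).$$
Comparing norms, we see that $\delta$ permutes the letters. Since $[S]$ is the set of operators $10\Phi(x)-4$ with $x$ a letter, (2) follows.
\end{proof}

\subsection{Frames}

We next describe the finite pieces from which our operators are assembled.

\begin{df}
A \emph{frame} $A$ consists of a finite-dimensional Hilbert space $K_A$, a finite nonempty spanning set $V_A$ of unit vectors, a finite set $I_A$ of indices, and contractions $T_i$ on $K_A$ for $i\in I_A$. We require that:
\begin{itemize}
\item for $v,w\in V_A$, the number $\ip vw$ is a positive rational and each $\ip{T_iv}w$ is rational;
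\item each $T_i$ and $T_i^*$ preserves the set of rays $C_A:=\{tv:t\ge0,\ v\in V_A\}$.
\end{itemize}
\end{df}

We write $T_\emptyset:=1$ and call the numbers $\ip{T_iv}w$, for $i\in I_A\cup\{\emptyset\}$, the \emph{entries} of $A$. They are nonnegative and determine $A$. In particular, there are only countably many frames up to isomorphism.

\begin{df}
We call $A$ a \emph{subframe} of $B$, and write $A\le B$, if $K_A\subseteq K_B$, $V_A\subseteq V_B$, $I_A\subseteq I_B$, and the projection $P$ onto $K_A$ satisfies:
\begin{enumerate}
\item[(E1)] for $i\in I_A$, the operator $T_i$ of $B$ commutes with $P$ and restricts to the operator $T_i$ of $A$;
\item[(E2)] for each $v\in V_B$ there are $\bar v\in V_A$ and $\lambda_v>0$ with $Pv=\lambda_v\bar v$;
\item[(E3)] $\ip{T_iv}w\le\ip{T_i\bar v}{\bar w}$ for all $v,w\in V_B$ and $i\in I_A\cup\{\emptyset\}$.
\end{enumerate}
An \emph{embedding} is an isomorphism onto a subframe.
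\end{df}

Note that $\lambda_v=\ip v{\bar v}$ and that $\le$ is transitive.

Let $(X,d)$ be a metric space and put $k(x,y):=e^{-d(x,y)}$. The triangle inequality then reads $k(x,y)k(y,z)\le k(x,z)$.

\begin{df}
An \emph{$X$-frame} is a frame $A$ together with a set of \emph{marked} indices and a \emph{labelling} $f:V_A\to X$ such that
\begin{equation}\tag{L}
\ip{T_iv}w<k(fv,fw)
\end{equation}
whenever $i$ is marked, and also whenever $i=\emptyset$ and $v\ne w$. For $X$-frames, $A\le B$ means in addition that $A$ inherits its marks and labels from $B$.
\end{df}

Unmarked indices are not constrained by $X$ at all. This freedom, expressed in part (3) of the next lemma, is what will allow us to hide $X$.

\begin{lemma}\label{constructions}\
\begin{enumerate}
\item (Amalgams.) If $A\le B$ and $A\le B'$ are $X$-frames, there is an $X$-frame containing copies of $B$ and $B'$ over $A$ and using only their labels.
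\item (Prisms.) Let $f_0,f_1$ be two labellings making $A$ an $X$-frame, with the same marks. Let $q$ be a rational with $0<q<k(f_0v,f_1v)$ for all $v\in V_A$, and let $e_0,e_1\in\R^2$ be unit vectors with $\ip{e_0}{e_1}=q$. The space $K_A\otimes\R^2$, the operators $T_i\otimes1$, and the vectors $v\otimes e_j$ labelled by $f_jv$ form an $X$-frame. For $j=0,1$, the map $\eta\mapsto\eta\otimes e_j$ embeds $(A,f_j)$ into it.
\item (Extension of labels.) Let $(A,f)$ be an $X$-frame and let $A\le B$ as frames. Label $v\in V_B$ by $f\bar v$ and mark no new indices. Then $B$ is an $X$-frame extending $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use the space $K_A\oplus(K_B\ominus K_A)\oplus(K_{B'}\ominus K_A)$ and the vectors $V_B\cup V_{B'}$, and make the new indices of $B$ and $B'$ disjoint. For $i\in I_A$, let $T_i$ be the common extension of the two given operators. Extend every other $T_i$ by zero.

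The projection onto $K_B$ commutes with $T_i$ for $i\in I_B$, and it sends $w\in V_{B'}$ to $\lambda_w\bar w$ with $\bar w\in V_A$. The same holds with $B$ and $B'$ exchanged. This gives (E1), (E2), and preservation of the rays.

Up to exchanging $B$ and $B'$, every entry that is not already an entry of $B$ or $B'$ has one of the forms
\begin{align*}
\ip{T_iv}w&=\lambda_w\ip{T_iv}{\bar w},\quad \ip{T_iw}v=\lambda_w\ip{T_i\bar w}v&&(i\in I_B\cup\{\emptyset\}),\\
\ip{T_iw}{w'}&=\lambda_w\lambda_{w'}\ip{T_i\bar w}{\bar w'}&&(i\in I_B\setminus I_A),
\end{align*}
where $v\in V_B$ and $w,w'\in V_{B'}$. For $i=\emptyset$ we may assume $v\notin V_A$, so that $v\neq\bar w$. These formulae give rationality, and positivity of the inner products. Together with (E3) for $A\le B'$, they give (E3) for the inclusion of $B$; the inclusion of $B'$ is symmetric. Since $\lambda_w\le k(fw,f\bar w)$, they also give (L) by the triangle inequality.

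(2) The projection onto $K_A\otimes e_0$ sends $v\otimes e_1$ to $q\,v\otimes e_0$, and symmetrically. The new entries are the numbers $q\ip{T_iv}w$. Thus we have a frame and two embeddings. If $i$ is marked or $i=\emptyset$, then
$$q\ip{T_iv}w<k(f_0v,f_0w)\,k(f_0w,f_1w)\le k(f_0v,f_1w).$$
The same holds with $f_0$ and $f_1$ exchanged, which proves (L).

(3) Condition (L) follows from (E3), except when $i=\emptyset$, $v\ne w$ and $\bar v=\bar w$. In that case it reads $\ip vw<1$.
\end{proof}

\subsection{One sequence of operators for all metric spaces}

Let $D$ be a countable dense subset of $X$. Consider a chain $A_0\le A_1\le\cdots$ of $X$-frames with labels in $D$, where $A_0$ has one vector and no indices. Call the chain \emph{rich} if every $X$-frame $B\ge A_n$ with labels in $D$ embeds into some $A_m$, preserving marks and labels, by an embedding that is the identity on $A_n$.

Say that an embedding $\varphi$ between the underlying frames of two $X$-frames is \emph{$q$-good} if it preserves marked and unmarked indices and $k(fv,f\varphi v)>q$ for all $v$.

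\begin{lemma}\label{step}
Let $(A_n)$ be rich, let $B$ be any $X$-frame, and let $q,q'\in(0,1)$ be rational. If $\varphi:A_n\to B$ is $q$-good, there are $m>n$ and a $q'$-good embedding $\psi:B\to A_m$ such that $\psi\varphi$ is the identity on $I_{A_n}$ and
$$\|\psi\varphi\eta-\eta\|\le\sqrt{2-2q}\,\|\eta\|\qquad(\eta\in K_{A_n}).$$
\end{lemma}

\begin{proof}
All the relevant inequalities are strict. So we can perturb the labelling of $B$ to a labelling $h:V_B\to D$ that still satisfies (L), with $k(fv,hv)>q'$ for $v\in V_B$ and $k(fv,h\varphi v)>q$ for $v\in V_{A_n}$.

Form the prism over $A_n$ with labellings $f$ and $h\varphi$. Amalgamate it with $(B,h)$, identifying $A_n\otimes e_1$ with $\varphi(A_n)$. The result has labels in $D$ and extends $A_n\otimes e_0\cong A_n$. By richness, it has an embedding $\chi$ into some $A_m$, $m>n$, that fixes the indices of $A_n$ and satisfies $\chi(\eta\otimes e_0)=\eta$. Let $\psi$ be the restriction of $\chi$ to $B$. Then $\psi\varphi\eta=\chi(\eta\otimes e_1)$, and $\|e_1-e_0\|=\sqrt{2-2q}$.
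\end{proof}

\begin{prop}\label{universal}
To each metric $d$ on $\N$ one can assign, in a Borel way, a sequence $(T_i^d)_{i\in\N}$ of contractions on $\ell^2$ and a set $I^d\subseteq\N$ such that, for all $d,d'$:
\begin{enumerate}
\item there are an orthogonal operator $U$ and a permutation $\alpha$ of $\N$ with $UT_i^dU^*=T^{d'}_{\alpha(i)}$ for all $i$;
\item if $X_d$ and $X_{d'}$ are isometric, one can also arrange $\alpha(I^d)=I^{d'}$;
\item if an orthogonal operator on $\ell^2\otimes\ell^2$ conjugates
$\{1\otimes T_i^d,\,1\otimes(T_i^d)^*:i\in I^d\}$
onto the corresponding set for $d'$, then $X_d$ and $X_{d'}$ are isometric.
\end{enumerate}
\end{prop}

\begin{proof}
We build a rich chain for $X=X_d$ and $D=\N$. Independently of $d$, fix an enumeration of the extensions of each frame with marks and labels in $\N$, ignoring (L). Also fix a bookkeeping that visits each pair $(n,j)$ at some stage $s\ge n$. At that stage, if the $j$th extension of $A_n$ satisfies (L), amalgamate it with $A_s$ over $A_n$ to get $A_{s+1}$. Otherwise let $A_{s+1}=A_s$. Each decision depends on finitely many inequalities involving $d$, so the construction is Borel.

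Let $K$ be the completion of $\bigcup_nK_{A_n}$, and let $V:=\bigcup_nV_{A_n}$. By (E1), each index defines a contraction $T_i$ on $K$. By richness, $K$ is infinite-dimensional and there are infinitely many indices. Number the indices in order of appearance, identify $K$ with $\ell^2$ by Gram--Schmidt, and let $I^d$ be the set of marked indices. We use primes for the objects built from $d'$.

\medskip\noindent\textbf{Proof of (1):} By Lemma \ref{constructions}(3), every \emph{frame} extending $A_n$ can be made into an $X$-frame extending $A_n$. It therefore embeds into some $A_m$ over $A_n$. The same holds for $(A_n')$. Starting from $A_0\cong A_0'$, we can thus choose embeddings of frames alternately in the two directions, so that each composite of two consecutive ones is an inclusion. The limit gives $U$ and $\alpha$.

\medskip\noindent\textbf{Proof of (2):} Identify $X_d$ with $X_{d'}$. The two chains now have labels in two dense subsets of one space. Choose rationals $q_j\in(0,1)$ such that the numbers $\epsilon_j:=\sqrt{2-2q_j}$ are summable and the isomorphism $\varphi_0:A_0\to A_0'$ is $q_0$-good. Applying Lemma \ref{step} alternately to the two chains gives $q_j$-good embeddings
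$$A_0\xrightarrow{\varphi_0}A_0'\xrightarrow{\varphi_1}A_{n_1}\xrightarrow{\varphi_2}A'_{n_2}\xrightarrow{\varphi_3}\cdots$$
whose domains exhaust both chains. Each $\varphi_{j+1}\varphi_j$ is the identity on indices and is within $\epsilon_j$ of the inclusion in operator norm. For $\eta$ in the domain of $\varphi_j$,
\begin{align*}
\|\varphi_{j+2}\eta-\varphi_j\eta\|&\le\|\varphi_{j+2}(\eta-\varphi_{j+1}\varphi_j\eta)\|+\|\varphi_{j+2}\varphi_{j+1}\varphi_j\eta-\varphi_j\eta\|\\
&\le(\epsilon_j+\epsilon_{j+1})\|\eta\|.
\end{align*}
So the even maps converge pointwise to an isometry $U:K\to K'$, and the odd maps converge to its inverse. On indices, $\varphi_{j+2}$ extends $\varphi_j$, and we obtain a bijection $\alpha$ that preserves marks. For fixed $i$ and $\eta\in\bigcup_nK_{A_n}$, we have $\varphi_{2j}T_i\eta=T'_{\alpha(i)}\varphi_{2j}\eta$ for all large $j$. Hence $UT_i=T'_{\alpha(i)}U$.

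\medskip\noindent\textbf{Proof of (3):} Let $\mathcal T$ be the weak closure of $\{T_i,T_i^*:i\in I^d\}$, and let $Y$ be the norm closure of $V$. By (L), the labelling is uniformly continuous, so it extends to $f:Y\to X_d$. Prisms over $A_0$ show that every point of $\N$ is a label, so $f$ has dense range. For $y\in Y$, let $e_y$ be the projection onto $\R y$.

\claim1 For $y,y'\in Y$, the operator $k(fy,fy')\ip{\cdot}{y}y'$ belongs to $\mathcal T$. In particular, $e_y\in\mathcal T$.

\pfclaim1 Take $v,w\in V$ and a rational $c$ with $0<c<k(fv,fw)$. For large $n$, extend $A_n$ by one new marked index with operator $c\ip\cdot vw$. This is an $X$-frame, since for $a,b\in V_{A_n}$
$$c\ip av\ip wb<k(fa,fv)\,k(fv,fw)\,k(fw,fb)\le k(fa,fb).$$
By richness, there is $i_n\in I^d$ such that $T_{i_n}$ agrees with $c\ip\cdot vw$ on $K_{A_n}$. So $T_{i_n}\to c\ip\cdot vw$ strongly. The claim follows by taking limits in $c$, $v$ and $w$.

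\claim2 The minimal nonzero projections in $\mathcal T$ are exactly the $e_y$, $y\in Y$.

\pfclaim2 Let $C$ be the norm closure of $\bigcup_nC_{A_n}$. Its unit vectors are the elements of $Y$. If $P_n$ is the projection onto $K_{A_n}$, then $P_nC\subseteq C_{A_n}$ by (E2). Suppose that $\eta$ lies in the weak closure of $C$. Since $P_n$ has finite rank and $C_{A_n}$ is closed, $P_n\eta\in C_{A_n}$ for all $n$, and hence $\eta\in C$. So $C$ is weakly closed.

Every $T_i$ and $T_i^*$ preserves $C$, and therefore so does every member of $\mathcal T$. A nonzero projection $e\in\mathcal T$ cannot annihilate all of $V$. Its range thus contains a unit vector $y\in C$, so that $e_y\le e$. With Claim 1, this proves Claim 2.

\medskip
By (L) and continuity, $0\le\ip{Ty}{y'}\le k(fy,fy')$ for all $T\in\mathcal T$ and $y,y'\in Y$. Claim 1 shows that the upper bound is attained. Therefore
$$d(fy,fy')=-\log\sup_{T\in\mathcal T}\|e_{y'}Te_y\|.$$
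So $X_d$ is the metric completion of the set of minimal nonzero projections of $\mathcal T$, under a pseudometric defined from products and norms in $\mathcal T$. This description is unchanged by tensoring with an identity operator and by orthogonal conjugation, which proves (3).
\end{proof}

\subsection{Hiding the marks}

\begin{proof}[Proof of Theorem A]
Let $T=(T_i)$ be a sequence of contractions on $K=\ell^2$ and let $\vec L\in\LO^\N$. On $\ell^2(\N\times\N)$, let $p_i$ be the projection onto $\ell^2(\{i\}\times\N)$. Let $p_{i,n}\le p_i$ be the projection onto the closed span of the basis vectors $\delta_{(i,m)}$ with $m\le_{L_i}n$. Let $S(T,\vec L)$ list, in a fixed order, the following operators on $K\oplus\ell^2(\N\times\N)\cong\ell^2$:
$$(-1)\oplus0,\qquad T_i\oplus p_i\quad(i\in\N),\qquad 0\oplus(-\tfrac12p_{i,n})\quad(i,n\in\N).$$
Put $\n(T,\vec L):=\m(S(T,\vec L))$.

\claim1 If $UT_iU^*=T'_{\alpha(i)}$ and $L_i\cong L'_{\alpha(i)}$ for all $i$, where $U$ is orthogonal and $\alpha$ is a permutation, then $\n(T,\vec L)\cong\n(T',\vec L')$.

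\pfclaim1 The order isomorphisms combine to a permutation of $\N\times\N$. Apply Proposition \ref{factor}(1) to the direct sum of $U$ and the corresponding permutation operator.

\claim2 Suppose that $\n(T,\vec L)$ and $\n(T',\vec L')$ are stably isomorphic. Then there are a permutation $\beta$ and an orthogonal operator $U_0$ on $\ell^2\otimes K$ such that, for all $i$, we have $L_i\cong L'_{\beta(i)}$ and $U_0(1\otimes T_i)U_0^*$ is $1\otimes T'_{\beta(i)}$ or its adjoint.

\pfclaim2 Take $U$ from Proposition \ref{factor}(2). In $[S(T,\vec L)]$, the only negative semidefinite operator of norm $1$ is $(-1)\oplus0$. So $U=U_0\oplus U_1$ respects the two summands. The negative semidefinite operators of norm $1/2$ are the $0\oplus(-\frac12p_{i,n})$. What remains, apart from the identity, are the $T_i\oplus p_i$ and their adjoints.

Hence there is a permutation $\beta$ with $U_1(1\otimes p_i)U_1^*=1\otimes p_{\beta(i)}$, and $U_0$ acts on $1\otimes T_i$ as stated. Moreover, $U_1$ carries $\{1\otimes p_{i,n}:n\in\N\}$ onto $\{1\otimes p'_{\beta(i),n}:n\in\N\}$. As ordered sets of projections, these are copies of $L_i$ and $L'_{\beta(i)}$.

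\medskip
Fix one metric $d_0$. Pull $F$ back to $\LO^\N$ along the Borel map $\vec L\mapsto\n(T^{d_0},\vec L)$. By Claim 1, the resulting relation satisfies the hypothesis of Lemma \ref{hide}. We obtain nonisomorphic $L^0,L^1$ such that all the factors $\n(T^{d_0},\vec L)$, for $\vec L\in\{L^0,L^1\}^\N$, lie in one $F$-class $\mathcal C$.

For an arbitrary metric $d$, set $L_i^d:=L^1$ if $i\in I^d$ and $L_i^d:=L^0$ otherwise. Define
$$\n_d:=\n(T^d,\vec L^d).$$
This is a Borel function of $d$. By Proposition \ref{universal}(1) and Claim 1, $\n_d$ is isomorphic to $\n(T^{d_0},\vec L)$ for some $\vec L\in\{L^0,L^1\}^\N$. So $\n_d\in\mathcal C$ for every $d$.

If $X_d$ and $X_{d'}$ are isometric, then $\n_d\cong\n_{d'}$ by Proposition \ref{universal}(2) and Claim 1. Conversely, suppose that $\n_d$ and $\n_{d'}$ are stably isomorphic. Since $L^0\not\cong L^1$, the permutation in Claim 2 carries $I^d$ onto $I^{d'}$. Proposition \ref{universal}(3) then shows that $X_d$ and $X_{d'}$ are isometric. By Fact \ref{complete}, isomorphism on $\mathcal C$ is complete.

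Now let $F$ be elementary equivalence. The factors $\n_d$ are full, and property Gamma is axiomatizable \cite{FHS}. So we obtain a theory all of whose separable models are full. For a McDuff theory, repeat the argument with $\n(T,\vec L)\mathbin{\bar\otimes}\mathcal R$ in place of $\n(T,\vec L)$. Claim 2 remains true by Popa's theorem \cite[Theorem 5.1]{PoMc} that full II$_1$ factors which become isomorphic after tensoring with $\mathcal R$ are stably isomorphic. Being McDuff is also axiomatizable \cite{FHS}.
\end{proof}

\section{Miscellanea}

\subsection{Property (T) and the first-order fundamental group}

We turn to Theorem B. Elementary equivalence will come from a zero--one law. Nonisomorphism will come from the following form of a separability argument going back to Connes; compare \cite{NPS,PoICM}.

\begin{lemma}\label{sep}
Let $G$ be a countable group with property (T) and let $\n$ be a separable II$_1$ factor. Let $(\pi_j)$ be an uncountable family of projective unitary representations of $G$ in nonzero corners $p_jM_{n_j}(\n)p_j$. Then there are $j\neq l$ with $n_j=n_l=n$ such that the projective representation $\xi\mapsto\pi_j(g)\xi\pi_l(g)^*$ on $p_jL^2(M_n(\n))p_l$ has a nonzero finite-dimensional invariant subspace.
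\end{lemma}

\begin{proof}
Passing to an uncountable subfamily, assume that $n_j=n$ and that the traces of the $p_j$ are bounded away from zero. Let $\epsilon>0$. By separability, there are $j\ne l$ such that $\|p_j-p_l\|_2<\epsilon$ and $\|\pi_j(g)-\pi_l(g)\|_2<\epsilon$ on a finite Kazhdan set. That set moves the vector $p_jp_l$ by at most $2\epsilon$, and the norm of this vector stays bounded below as $\epsilon\to0$.

The projection onto $\mathbb Cp_jp_l$ is therefore almost invariant for the conjugation action on Hilbert--Schmidt operators, which is an ordinary representation. For small $\epsilon$, property (T) gives a nonzero invariant Hilbert--Schmidt operator $Q$. Take an eigenspace of $Q^*Q$ for a nonzero eigenvalue.
\end{proof}

Twisted group factors that also have a group measure space decomposition were recently used in \cite{Ex} to give property (T) factors with nontrivial fundamental group. The rescaling identity below is a form of Rieffel's Morita equivalence of rotation algebras \cite{Ri}, and we claim no novelty for it. Our use of it is to make the theory invariant under an ergodic action.

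\begin{proof}[Proof of Theorem B(1)]
For irrational $\theta$, the action defining $\m_\theta$ is free and ergodic. The characters of $\R^3/\Z^3$ and the group unitaries generate $\m_\theta$. Together they form a projective representation of
$$G:=(\Z^3\oplus\Z^3)\rtimes\SL_3(\Z),$$
where $\SL_3(\Z)$ acts by the standard representation and its dual. The group $G$ has property (T), being the product of two subgroups isomorphic to the Kazhdan group $\Z^3\rtimes\SL_3(\Z)$. Conjugation by these unitaries is an ordinary representation of $G$ on any $\m_\theta$-bimodule, so $\m_\theta$ has property (T).

There are fixed $a,b\in G$ whose unitaries have commutator $e^{2\pi i\theta}$ for every $\theta$. Suppose that uncountably many $\m_\theta$ were stably isomorphic to one factor. We may assume that these $\theta$ are distinct modulo $\mathbb Q$. Lemma \ref{sep} gives two of them, $\theta$ and $\theta'$, and two matrices with commutator $e^{2\pi i(\theta-\theta')}$. Taking determinants gives $\theta-\theta'\in\mathbb Q$, a contradiction.

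For rationally independent $x,y\in\R$, let $\Sigma:=x\Z+y\Z$. The group $\Sigma^3\rtimes\SL_3(\Z)$ acts freely and ergodically on $\R^3$ by affine maps preserving Lebesgue measure. Let $\n_{x,y}$ be the corner of the resulting II$_\infty$ factor given by $[0,1]^3$. It is a Borel function of $(x,y)$, as one sees by computing the moments of the group unitaries cut down by rational boxes.

The factor $\n_{x,y}$ depends only on $\Sigma$. It is therefore invariant under the linear action of $\SL_2(\Z)$ on the pairs $(x,y)\in\R^2$. This action is ergodic by Moore's theorem \cite[Section 2.2]{Zi}. Hence there is a theory $\mathsf T$ with $\n_{x,y}\models\mathsf T$ for almost all $(x,y)$.

The normal subgroup $y\Z^3$ has the fundamental domain $[0,|y|)^3$. The orbit relation restricted to this domain is that of the quotient group acting on $\R^3/y\Z^3$. After rescaling by $y$, this is the action defining $\m_{x/y}$. Comparing volumes gives
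$$\n_{x,y}\cong\m_{x/y}^{\,1/|y|^3}.$$
By Fubini's theorem, there is a conull set $\Theta$ such that, for $\theta\in\Theta$, we have $\m_\theta^t\models\mathsf T$ for almost all $t$. Fix $\theta\in\Theta$ and one such value $t_0$. The first-order fundamental group $\{s:\m_\theta^{t_0s}\equiv\m_\theta^{t_0}\}$ is a closed subgroup of $\R_+$ \cite[Section 4.4]{GH}. It is conull, so it equals $\R_+$. Thus $\m_\theta^t\models\mathsf T$ for all $t>0$.
\end{proof}

Under CH, elementarily equivalent separable factors have isomorphic ultrapowers along any nonprincipal ultrafilter on $\N$. The factors $\m_\theta$, $\theta\in\Theta$, then have a common ultrapower, and its fundamental group is $\R_+$.

\subsection{Group factors}

\begin{proof}[Proof of Theorem B(2)]
Let $\mathbb F_2=\langle a,b\rangle$, let $R:=\Z[\mathbb F_2]$, and let $E:=\mathrm{EL}_3(R)$. Since $R$ is a finitely generated ring, $G:=R^3\rtimes E$ has property (T) \cite{EJ,Ka}. For $z\in2^\Z$, put
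$$H_z:=\langle b^nab^{-n}:z(n)=1\rangle,\qquad G_z:=\Z[\mathbb F_2/H_z]^3\rtimes E.$$
Each $G_z$ is a quotient of $G$, so it has property (T).

We check that $G_z$ is icc. Nonzero vectors of $\Z[\mathbb F_2/H_z]^3$ have infinite $E$-orbits, so it suffices to show that $E$ is icc. Suppose that $g\in E$ has a finite conjugacy class. Then $g$ commutes with a nonzero power of each elementary matrix. As $R$ has no additive torsion, $g$ commutes with each elementary matrix. So $g$ is scalar with entry a central unit of $R$, that is, $g=\pm1$. The augmentation maps $E$ into $\SL_3(\Z)$, which excludes $-1$.

Shifting $z$ conjugates $H_z$, and so does not change the isomorphism type of $G_z$. Thus the theory of $L(G_z)$ is a shift-invariant Borel function of $z$. It is therefore constant on a set that is conull for the Bernoulli measure.

It remains to see that only countably many $L(G_z)$ can be stably isomorphic to a given factor. Otherwise, apply Lemma \ref{sep} to the resulting representations of $G$, obtaining $z\neq z'$. By symmetry, we may assume that there is $h\in H_z\setminus H_{z'}$. The element $(h-1,0,0)$ of $G$ is trivial in $G_z$ and has infinite order in $G_{z'}$. In the representation of Lemma \ref{sep}, it thus acts as multiplication on one side by a Haar unitary. Such an operator has no eigenvectors, contradicting the lemma.
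\end{proof}

\subsection{Other classes of structures}

In the terminology of Clemens \cite{Cl}, Theorem A shows that a complete relation is prime to every Borel equivalence relation.

\begin{cor}
Let $E$ be a complete equivalence relation, and let $F\supseteq E$ be a Borel equivalence relation on the same space. Then the restriction of $E$ to some $F$-class is complete.
\end{cor}

\begin{proof}
Let $r$ be a Borel reduction of isomorphism of II$_1$ factors to $E$. Apply Theorem A to the pullback of $F$ along $r$. The class obtained is mapped by $r$ into one $F$-class.
\end{proof}

So if a Borel class of separable metric structures has a complete isomorphism relation, then so do the members of the class satisfying one complete theory. By Sabok's theorem \cite{Sa}, this applies to separable C$^*$-algebras.

Our arguments do not produce an explicit theory in Theorem A, nor an explicit member of $\Theta$ in Theorem B. This leaves two natural questions.

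\begin{question}
Is isomorphism complete on the separable models of the theory of $L(\mathbb F_2)$?
\end{question}

\begin{question}
If $\theta$ is a quadratic irrational and $\m_{\theta'}\equiv\m_\theta$, must $\m_{\theta'}$ be isomorphic to $\m_\theta$?
\end{question}

\end{document}
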